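\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\BD}{\mathcal{G}^{\mathrm{BD}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pair}[2]{(#1\mid #2)}
\newcommand{\twist}[1]{\overleftarrow{#1}}

\begin{document}

\title{Mirkovi\'c--Vilonen cycles as theta functions}
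\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a maximal unipotent subgroup of a complex semisimple group. We prove, in every Lie type, that the Mirkovi\'c--Vilonen basis of $\CC[N]$ is the theta basis of Gross, Hacking, Keel and Kontsevich. In particular, it contains all cluster monomials. For the Grassmannian $\Gr_{k,n}$, it follows that the Marsh--Scott twist maps the Mirkovi\'c--Vilonen basis into itself. It also follows that the Laurent coefficients of every cluster variable, in every seed, are intersection multiplicities in a Beilinson--Drinfeld Grassmannian. The proof rests on a characterization of theta functions by the vanishing of certain structure constants.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Scott~\cite{Scott}, the homogeneous coordinate ring $\CC[\Gr_{k,n}]$ of the Grassmannian is a cluster algebra. Marsh and Scott~\cite{MS} introduced a twist $f\mapsto\twist{f}$ on this ring, a relative of the twist of~\cite{BFZ96,BZ97}. They showed that the Laurent expansion of a twisted Pl\"ucker coordinate, in the seed of a Postnikov diagram, is a scaled dimer partition function. Their formula concerns finitely many cluster variables and finitely many seeds, although there are usually infinitely many of both. Higher dimer covers give expansions of other functions in the same seeds~\cite{FLL,EMW,BCGMMW}, but the contribution of a cover need not be positive.

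In this paper we identify a geometric basis which contains all of the cluster variables, is stable under the twist, and accounts for the Laurent coefficients in all seeds. The Pl\"ucker coordinates are its elements of degree one.

The natural setting is the coordinate ring of a maximal unipotent subgroup $N$ of a simply connected complex semisimple group $G$. The geometric Satake correspondence~\cite{MV} gives $\CC[N]$ a basis $\{\psi_Z\}$, the \emph{Mirkovi\'c--Vilonen (MV) basis}. It is indexed by certain subvarieties $Z$ of the affine Grassmannian of the Langlands dual group, and its structure constants are intersection multiplicities~\cite{BKK}. The ring $\CC[N]$ is also a cluster algebra, as is the coordinate ring $R_w\subseteq\CC[N]$ of each Schubert cell. Gross, Hacking, Keel and Kontsevich~\cite{GHKK} attach to such an algebra a family of \emph{theta functions} $\theta_g$, defined by counting broken lines in a scattering diagram.

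We prove that the two constructions agree.

\begin{theorem}\label{t:main}
For every element $w$ of the Weyl group, the elements of the MV basis lying in $R_w$ form a basis of $R_w$. They are precisely the theta functions of the cluster algebra $R_w$ which lie in $R_w$. In particular, the MV basis of $\CC[N]$ is its theta basis.
\end{theorem}

The correspondence is explicit: the $g$-vector of $\psi_Z$ is obtained from the Lusztig datum of $Z$ by the linear substitution~\eqref{e:mg} below.

\begin{corollary}\label{c:main}
\begin{enumerate}[(a)]
\item Every cluster monomial of $R_w$ belongs to the MV basis.
\item In every seed of $R_w$, the nonzero Laurent coefficients of an MV basis element of $R_w$ are intersection multiplicities. In particular, they are positive integers.
\item The multiplicities in the fusion of two MV cycles are weighted counts of pairs of broken lines.
\item The theta basis of $\CC[N]$ is biperfect in the sense of~\cite{BKK}. In particular, it induces a basis of every irreducible representation of $G$.
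\end{enumerate}
\end{corollary}

Each graded piece of $\CC[\Gr_{k,n}]$ is an irreducible representation of $\mathrm{SL}_n$, so this ring also has an MV basis.

\begin{theorem}\label{t:grass}
Let $2\le k\le n-2$. The MV basis of $\CC[\Gr_{k,n}]$ consists of the theta functions lying in $\CC[\Gr_{k,n}]$. It contains all cluster monomials, and it is mapped into itself by the twist and by the cyclic shift. In every seed, the nonzero Laurent coefficients of its elements are intersection multiplicities.
\end{theorem}

The equality of the MV and theta bases was conjectured by Kamnitzer~\cite{K22}; the question goes back to~\cite{GS,GHKK}. Corollary~\ref{c:main}(a) was conjectured by Anderson and Kogan~\cite{AK} in type $A$, and by Baumann, Kamnitzer and Knutson~\cite{BKK} in general. Baumann, Gaussent and Littelmann~\cite{BGL} proved it for the clusters of certain reduced words. In the simply laced case, the analogous statement is proved in~\cite{GLS11} for the dual semicanonical basis and in~\cite{KKKO} for the dual canonical basis. Both of these bases differ from the MV basis in types $A_5$ and $D_4$~\cite{BKK}. Indeed, there are in general infinitely many bases containing the cluster monomials~\cite{Qin}, so Theorem~\ref{t:main} is considerably stronger than Corollary~\ref{c:main}(a).

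We do not compute the multiplicities. Instead, we show that theta functions are determined by a few of their values and by the vanishing of certain structure constants. To obtain the same vanishing for MV cycles, we follow the zeros of the cluster variables of the dual group along a loop whose two poles collide. Grouping these zeros into non-archimedean discs is an idea borrowed from the spines and twigs of Keel and Yu~\cite{KY}. The indexing of MV cycles by tropical points of the dual group is due to Kamnitzer~\cite{K10}, and was extended by Goncharov and Shen~\cite{GS}.

Here is the plan of the paper. Sections~\ref{s:cluster} and~\ref{s:theta} recall the cluster structure and the theta functions. Section~\ref{s:unique} contains the characterization of theta functions (Theorem~\ref{t:unique}). In Section~\ref{s:MV} we collect the facts about MV cycles that we need, and in Section~\ref{s:fusion} we prove the vanishing statement (Proposition~\ref{p:MVseparated}). Theorem~\ref{t:main} is proved in Section~\ref{s:main} and illustrated in Section~\ref{s:example}. Section~\ref{s:twist} treats the Grassmannian and its twist, and Section~\ref{s:future} records two questions.

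\section{Cluster structure of the unipotent group}\label{s:cluster}

Let $\alpha_i$, $\omega_i$, $\alpha_i^\vee$ and $\omega_i^\vee$ be the simple roots, fundamental weights, simple coroots and fundamental coweights of $G$. Put $c_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $L(\lambda)$ be the irreducible representation with highest weight vector $v_\lambda$. For an extremal weight $\gamma$, let $v_\gamma$ be the vector of weight $\gamma$ obtained from $v_\lambda$ by applying maximal divided powers of Chevalley generators. Let $v_\gamma^*$ be the corresponding coordinate function. We define
\[
\Psi_\lambda:L(\lambda)\hookrightarrow\CC[N],\quad \Psi_\lambda(v)(u)=v_\lambda^*(uv),
\qquad\text{and}\qquad
\Delta_{\gamma,\gamma'}(u)=v_\gamma^*(uv_{\gamma'}).
\]

Fix a reduced word $(i_1,\ldots,i_\ell)$ for $w$. Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Thus $w_0$ is the identity; the longest element of the Weyl group will be written $w_\circ$. Let $k^+$ and $k^-$ be the next and the previous positions carrying the letter $i_k$. If there is no such position we put $k^+=\infty$ or $k^-=-\infty$, and terms with an infinite index are read as zero. Set
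\[
x_k=\Delta_{\omega_{i_k},\,w_k\omega_{i_k}},\qquad
E_k=\Delta_{w_{k-1}\omega_{i_k},\,w_k\omega_{i_k}},\qquad
R_w=\CC[E_1,\ldots,E_\ell].
\]
The indices in $J=\{j: j^+\le\ell\}$ are \emph{mutable}, and the others are \emph{frozen}. The exchange matrix $B=(b_{kj})$, with $1\le k\le\ell$ and $j\in J$, is given by
\begin{equation}\label{e:B}
b_{kj}=\begin{cases}
1,&k=j^-;\\
-1,&k=j^+;\\
c_{i_ki_j},&k<j<k^+<j^+;\\
-c_{i_ki_j},&j<k<j^+<k^+;\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
The last nonzero entry of column $j$ is in row $j^+$, so $B$ is injective. We write $B^\vee=(b^\vee_{kj})$ for the matrix obtained by transposing the Cartan matrix in~\eqref{e:B}.

Let $\e_k$ denote the $k$th unit vector, and put $y_j=x^{B\e_j}$. Write $h\preceq g$ if $h\in g+B\NN^J$, where $\NN=\ZZ_{\ge0}$. A formal series is \emph{pointed at} $g\in\ZZ^\ell$ if it is $x^g$ times a power series in the $y_j$ with constant term $1$.

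\begin{theorem}[\cite{BFZ05,GLS11,GY}]\label{t:cluster}
The algebra $R_w$ is a polynomial ring in the $E_k$, and $R_{w_\circ}=\CC[N]$. It is the cluster algebra, with coefficients not inverted, whose initial seed is $((x_1,\ldots,x_\ell),B)$. Each $E_k$ is a cluster variable or a coefficient, and is pointed at $\e_k-\e_{k^-}$.
\end{theorem}

Let $\delta_k$ be the squared length of $\alpha_{i_k}$. Then $\delta_jb_{jk}=-\delta_kb_{kj}$ for $j,k\in J$. For $n\in\NN^J$ and $g\in\RR^\ell$, put
\[
\pair{n}{g}=\sum_{j\in J}\delta_jn_jg_j,\qquad n^\perp=\{g:\pair{n}{g}=0\}.
\]
Note that $\pair{n}{Bn}=0$.

We shall use three systems of coordinates $a$, $m$ and $g$ on $\ZZ^\ell$. They are related by the unimodular substitutions
\begin{align}
m_k&=-a_k-a_{k^-}-\sum_{j<k<j^+}c_{i_ki_j}a_j,\label{e:am}\\
g_k&=m_k-m_{k^+}.\label{e:mg}
\end{align}
Let $\K$ be the monoid of those $g$ for which $m\in\NN^\ell$. We have $m_k=g_k+g_{k^+}+g_{k^{++}}+\cdots$. Hence $\K$ contains $\NN^\ell$, and every element of $\ZZ^\ell$ can be moved into $\K$ by increasing its frozen entries.

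\begin{lemma}\label{l:linear}
\begin{enumerate}[(a)]
\item For $j\in J$ we have $g_j=-\sum_kb^\vee_{kj}a_k$.
\item If $a=d$ is supported on $J$, then $g=Bd$.
\item Suppose that $a=d\in\NN^J$ is nonzero. Let $p$ be the least $j$ with $d_j\neq0$, and let $q$ be the greatest $j^+$ with $d_j\neq0$. Then $p<q$, and $m_p$, $m_q$ and $g_q$ are negative.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute~\eqref{e:am} into $g_j=m_j-m_{j^+}$. The terms in $a_j$ cancel, as do those in $a_k$ with $k<j<j^+<k^+$. What remains is (a).

If $a=\e_j$ with $j\in J$, then $m_j=m_{j^+}=-1$, while $m_k=-c_{i_ki_j}$ for $j<k<j^+$. All other entries of $m$ vanish. Applying~\eqref{e:mg} gives column $j$ of $B$, which proves (b). Part (c) follows from the same description of $m$.
\end{proof}

\section{Theta functions}\label{s:theta}

We need only the following features of broken lines~\cite[Def.~3.1]{GHKK}. A broken line with endpoint $Q$ is a piecewise linear path $(-\infty,0]\to\RR^\ell$ ending at $Q$. Each of its finitely many segments carries an \emph{exponent} $h\in\ZZ^\ell$ and has velocity $-h$. At each bend there is a nonzero $n\in\NN^J$, the \emph{class} of the bend, such that the bend lies on $n^\perp$ and the exponent increases by $Bn$. Each broken line has a positive integer weight. The series $\theta_g$ is the weighted sum of the monomials $x^h$, where $h$ runs over the final exponents of the broken lines with initial exponent $g$ ending at a fixed generic point of the positive orthant.

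\begin{theorem}[{\cite[Thms.~1.13, 4.9 and Props.~3.6, 4.3, 6.4, 7.1]{GHKK}}]\label{t:GHKK}
\begin{enumerate}[(a)]
\item The series $\theta_g=x^gF_g(y)$ is pointed at $g$ and has nonnegative integer coefficients. The power series $F_g$ depends only on the principal part of $B$ and on the mutable entries of $g$.
\item Every cluster monomial is a theta function.
\item The coefficient of $\theta_h$ in $\theta_g\theta_{g'}$ is the weighted number of pairs of broken lines with initial exponents $g$ and $g'$, whose final exponents have sum $h$, and which end at a fixed generic point sufficiently close to $h$.
\item A change of seed induces a bijection between the labels of the theta functions. If $\theta_g$ is a Laurent polynomial, then the corresponding theta function of the new seed is also a Laurent polynomial, and they are the same rational function.
\end{enumerate}
\end{theorem}

Some of these statements are given in~\cite{GHKK} with principal coefficients. Since $B$ is injective, no two terms of the series are identified on specializing those coefficients to $1$.

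Suppose that $(f_g)$ is a family indexed by a submonoid of $\ZZ^\ell$, with a multiplication rule
\begin{equation}\label{e:kappa}
f_gf_{g'}=\sum_{d\in\NN^J}\kappa(g,g';d)\,f_{g+g'+Bd}.
\end{equation}
It is understood that $\kappa(g,g';d)=0$ if $g+g'+Bd$ is not in the submonoid. We order $\NN^J$ componentwise, and put
\[
C_d=\max_{0\le n\le d}\ \sum_{k\in J}d_k\,\bigl|\pair{n}{B\e_k}\bigr|.
\]

\begin{defn}\label{d:separated}
The rule~\eqref{e:kappa} is \emph{separated} if the following hold whenever $d\ne0$ and $\kappa(g,g';d)\neq0$.
\begin{enumerate}
\item[(S1)] The vector $d$ is a sum of nonzero vectors $n\in\NN^J$, for each of which $\pair{n}{g}$ and $\pair{n}{g'}$ are neither both greater than $C_d$ nor both less than $-C_d$.
\item[(S2)] There is an $n$ with $0<n\le d$ such that
\[
|\pair{n}{g'}|\le|\pair{n}{g}|+C_d
\qquad\text{or}\qquad
\pair{n}{g+Bd}\,\pair{n}{g'}<0.
\]
\end{enumerate}
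\end{defn}

\begin{prop}\label{p:thetaseparated}
The multiplication of theta functions is separated.
\end{prop}

\begin{proof}
Let $\gamma,\gamma'$ be a pair of broken lines as in Theorem~\ref{t:GHKK}(c), with $h=g+g'+Bd$ and endpoint $Q$. The classes of their bends have sum $d$. Each point of $\gamma$ is $Q$ plus a nonnegative combination of exponents $g+Be$ with $0\le e\le d$, and similarly for $\gamma'$.

Let $0<n\le d$. If $\pair{n}{g}$ and $\pair{n}{g'}$ both exceed $C_d$, then $\pair{n}{\cdot}$ is positive at $Q$ and on all of these exponents. It is therefore positive along both lines, so neither has a bend of class $n$. The negative case is the same. This proves (S1).

Suppose that (S2) fails. Then, for each $n$ with $0<n\le d$, the form $\pair{n}{\cdot}$ has the same nonzero sign at $g'$, at $h$, at $Q$ and on every exponent of $\gamma'$. Hence $\gamma'$ has no bends, and the final exponent of $\gamma$ is $g+Bd$. The last segment of $\gamma$ thus lies in $Q+\RR_{\ge0}(g+Bd)$, which meets none of the hyperplanes $n^\perp$ with $0<n\le d$. So $\gamma$ has no bends either, contradicting $d\ne0$.
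\end{proof}

\section{A characterization of theta functions}\label{s:unique}

In this section we prove a converse to Proposition~\ref{p:thetaseparated}.

\begin{theorem}\label{t:unique}
For each $g\in\K$, let $f_g$ be a Laurent polynomial pointed at $g$. Suppose that:
\begin{enumerate}[(a)]
\item the $f_g$ satisfy a separated multiplication rule~\eqref{e:kappa};
\item $f_{\e_k}=x_k$ for $1\le k\le\ell$;
\item for each nonzero $d\in\NN^J$ there is a $g\in\K$ with $\pair{d}{g}<0$ and $f_g=\theta_g$.
\end{enumerate}
Then $f_g=\theta_g$ for all $g\in\K$.
\end{theorem}

\begin{proof}
Both families are pointed, so there are unique formal expansions
\[
f_g=\theta_g+\sum_{d>0}\phi_d(g)\,\theta_{g+Bd}.
\]
Fix $d>0$, and assume inductively that $\phi_e$ vanishes on $\K$ for $0<e<d$. Write $\phi=\phi_d$, and let $\kappa^\theta$ denote the structure constants of the theta functions. Comparing the coefficients of $\theta_{g+g'+Bd}$ on the two sides of~\eqref{e:kappa} gives
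\begin{equation}\label{e:cocycle}
\phi(g)+\phi(g')-\phi(g+g')=\kappa(g,g';d)-\kappa^\theta(g,g';d).
\end{equation}
By (a) and Proposition~\ref{p:thetaseparated}, the right hand side is zero whenever $(g,g',d)$ violates (S1) or (S2). We use this to show that $\phi=0$.

\smallskip
\noindent\textbf{Step 1.}
Let $\Gamma$ be an open chamber of the hyperplane arrangement $\{n^\perp:0<n\le d\}$, and put
\[
\Gamma^+=\{g\in\Gamma\cap\K:\ |\pair{n}{g}|>C_d\text{ for }0<n\le d\}.
\]
This is a nonempty semigroup. Any element of $\ZZ^\ell$ can be moved into $\Gamma^+$ by adding a large multiple of an element of $\Gamma^+$ and then increasing the frozen entries. Hence $\Gamma^+$ generates the group $\ZZ^\ell$.

Condition (S1) fails for $g,g'\in\Gamma^+$, so $\phi$ is additive on $\Gamma^+$. It therefore agrees on $\Gamma^+$ with a unique linear form $\phi_\Gamma$.

\smallskip
\noindent\textbf{Step 2.}
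Let $\Gamma_1$ and $\Gamma_2$ be chambers separated by a single hyperplane $n_0^\perp\neq d^\perp$. Take $g\in\Gamma_1^+$ and $g'\in\Gamma_2^+$. The only summands allowed in (S1) are proportional to $n_0$, whereas $d$ is not. So (S1) fails.

Replacing $g$ by a large multiple, we may assume that $g+g'\in\Gamma_1^+$. Then~\eqref{e:cocycle} gives $\phi_{\Gamma_1}(g')=\phi_{\Gamma_2}(g')$. Since $g'\in\Gamma_2^+$ was arbitrary, $\phi_{\Gamma_1}=\phi_{\Gamma_2}$. It follows that there are linear forms $\phi_+$ and $\phi_-$ such that $\phi_\Gamma=\phi_\pm$ whenever $\pm\pair{d}{\cdot}$ is positive on $\Gamma$.

\smallskip
\noindent\textbf{Step 3.}
Now let $g$ be any element of $\K$ with $\pm\pair{d}{g}\ge0$. Since $\pair{d}{Bd}=0$, the point $g+Bd$ lies in the closure of a chamber $\Gamma$ on which $\pm\pair{d}{\cdot}$ is positive. Let $g'$ be a large multiple of an element of $\Gamma^+$. Then $g+g'\in\Gamma^+$, and (S2) fails. Hence
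\[
\phi(g)=\phi(g+g')-\phi(g')=\phi_\pm(g).
\]

\smallskip
\noindent\textbf{Step 4.}
For every $k$ we have $\pair{d}{\e_k}\ge0$, and $\phi(\e_k)=0$ by (b). Thus $\phi_+=0$. By Step 3, $\phi_-$ vanishes on $\K\cap d^\perp$, which spans $d^\perp$. By (c), it also vanishes at a point outside $d^\perp$. So $\phi_-=0$, and hence $\phi=0$.
\end{proof}

\section{Mirkovi\'c--Vilonen cycles}\label{s:MV}

In this section and the next, the fixed reduced word is a word for $w_\circ$.

Let $H$ be the Langlands dual group of $G$, with positive maximal unipotent subgroup $U$. Let $\G=H(\CC(\!(t)\!))/H(\CC[\![t]\!])$ be its affine Grassmannian. A weight $\mu$ of $G$ defines a point $L_\mu=t^\mu L_0$ of $\G$. For $v$ in the Weyl group and $\lambda$ dominant, put
\[
S_v^\mu=vU(\CC(\!(t)\!))v^{-1}L_\mu,\qquad \G^\lambda=H(\CC[\![t]\!])L_\lambda.
\]
An \emph{MV cycle of type $\lambda$} is a component $Y$ of the closure of some $\G^\lambda\cap S_{w_\circ}^\mu$. The classes $[Y]$ form a basis of $L(\lambda)$, in which $[Y]$ has weight $\mu$~\cite{MV}. A \emph{stable MV cycle of weight $\nu$} is a component of the closure of $S_1^0\cap S_{w_\circ}^{-\nu}$.

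The \emph{Beilinson--Drinfeld Grassmannian} $\BD$ classifies a point $s\in\mathbb{A}^1$, an $H$-torsor on the $t$-line, and a trivialization of the torsor away from $t=0$ and $t=s$. Its fibre over $s=0$ is $\G$. The local coordinates $t$ and $t-s$ identify its part over $s\ne0$ with $\G\times\G\times\CC^*$. The \emph{fusion} $Z*Z'$ of two stable MV cycles is the scheme-theoretic fibre over $0$ of the closure of $Z\times Z'\times\CC^*$ in $\BD$.

Let $\partial_i$ be the left-invariant derivation of $\CC[N]$ given by the $i$th Chevalley generator, so that $\Psi_\lambda$ intertwines this generator with $\partial_i$. For $f\neq0$, put $\partial_i^{\max}f=\partial_i^pf/p!$, where $p$ is maximal with $\partial_i^pf\ne0$.

\begin{theorem}[{\cite[\S6 and Thm.~7.11]{BKK}}]\label{t:BKK}
The algebra $\CC[N]$ has a basis $\{\psi_Z\}$ indexed by the stable MV cycles, in which $\psi_Z$ is homogeneous of the weight of $Z$. It has the following properties.
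\begin{enumerate}[(a)]
\item If $Y$ is an MV cycle of type $\lambda$, then $\Psi_\lambda([Y])=\psi_{t^{-\lambda}Y}$.
\item It is biperfect. In particular, it contains $1$ and is stable under each $\partial_i^{\max}$.
\item The components of $Z*Z'$ are stable MV cycles, and the coefficient of $\psi_{Z''}$ in $\psi_Z\psi_{Z'}$ is the multiplicity of $Z''$ in $Z*Z'$.
\end{enumerate}
\end{theorem}

For $m\in\NN^\ell$, put
\[
\mu_k=-\sum_{j\le k}m_j\beta_j,\qquad Z_m^\circ=\bigcap_{k=0}^{\ell}S_{w_k}^{\mu_k}.
\]

\begin{theorem}[{\cite[\S4]{K10}}]\label{t:Kam}
The closure $Z_m$ of the locally closed set $Z_m^\circ$ is a stable MV cycle. Every stable MV cycle is of this form for exactly one $m\in\NN^\ell$, called its \emph{Lusztig datum}.
\end{theorem}

If $g\in\K$ corresponds to $m$ under~\eqref{e:mg}, we write $\psi_g$ for $\psi_{Z_m}$.

The coordinates $a$ also have a geometric meaning. The $\omega_i^\vee$ are the fundamental weights of the simply connected cover of $H$, and we use the notation of Section~\ref{s:cluster} for its representations. Put $\gamma_k=w_k\omega_{i_k}^\vee$. Then
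\[
A_k(u)=v^*_{\omega_{i_k}^\vee}(uv_{\gamma_k}),\qquad 1\le k\le\ell,
\]
is the initial extended cluster of $\CC[U]$, and its exchange matrix is $B^\vee$. The order of a vector of Laurent series is the least order of its entries.

\begin{lemma}\label{l:orders}
Let $u\in U(\CC(\!(t)\!))$ satisfy $u^{-1}L_0\in Z_m^\circ$, and put $a_k=\ord(uv_{\gamma_k})$. Then $a$ and $m$ are related by~\eqref{e:am}. The same holds over any extension field of $\CC$.
\end{lemma}

\begin{proof}
We have $u^{-1}L_0\in S_{w_k}^{\mu_k}$, and $w_kUw_k^{-1}$ fixes $v_{w_k\omega_l^\vee}$. Hence
\begin{equation}\label{e:ord}
\ord(uv_{w_k\omega_l^\vee})=-\langle\mu_k,w_k\omega_l^\vee\rangle
\end{equation}
for all $k\ge0$ and all $l$. The left hand side is $a_j$, where $j\le k$ is the last position with $i_j=l$; it is $0$ if there is no such position. With $i=i_k$, we have
\[
w_{k-1}\omega_i^\vee+w_k\omega_i^\vee+\sum_{l\ne i}c_{il}\,w_k\omega_l^\vee=0.
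\]
Pair this identity with $-\mu_k=-\mu_{k-1}+m_k\beta_k$. The three terms give $a_{k^-}+m_k$, $a_k$ and $\sum_{j<k<j^+}c_{ii_j}a_j$ respectively.
\end{proof}

The next two lemmas are known (compare~\cite{K10,BGL}). We include proofs to fix the conventions.

\begin{lemma}\label{l:flag}
The function $x_k$ is a nonzero multiple of $\psi_{\e_k}$.
\end{lemma}

\begin{proof}
Let $\lambda=\omega_{i_k}$. The weight $w_k\lambda$ has multiplicity one in $L(\lambda)$, so $Y=\overline{\G^\lambda\cap S_{w_\circ}^{w_k\lambda}}$ is irreducible. By Theorem~\ref{t:BKK}(a), $x_k$ is a multiple of $\psi_{t^{-\lambda}Y}$. The variety $Y$ contains a Schubert variety of the partial flag variety $H\cdot L_\lambda$, and hence contains $L_{w_j\lambda}$ for $j\le k$.

Fix $j\le k$, and let $S_{w_j}^\mu$ be the orbit containing a general point of $Y$. Since $L_{w_j\lambda}$ lies in its closure, $\lambda\le w_j^{-1}\mu$ in the dominance order. Since $Y$ is closed and stable under the torus, $L_\mu\in Y\subseteq\overline{\G^\lambda}$, which gives the opposite inequality. Thus $\mu=w_j\lambda$.

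The Lusztig datum of $t^{-\lambda}Y$ therefore has $m_j=\langle\lambda,\alpha_{i_j}^\vee\rangle$ for $j\le k$. These entries account for the whole weight, so $m_j=0$ for $j>k$. By~\eqref{e:mg}, $g=\e_k$.
\end{proof}

The following is a form of Kamnitzer's parametrization of MV cycles by means of the twist of~\cite{BFZ96,BZ97}.

\begin{lemma}\label{l:param}
There is a morphism $u:(\CC^*)^\ell\to U$ such that $u(p)^{-1}L_0\in Z_m^\circ$ whenever each $p_k$ is a power series of order $m_k\ge0$.
\end{lemma}

\begin{proof}
Let $\mathsf{x}_i$ and $\mathsf{y}_i$ parametrize the positive and negative simple root subgroups of $H$. Regard $\alpha_i$ as a cocharacter of $H$. For a suitable lift $\dot s_i$ we have
\[
\mathsf{y}_i(p)=\mathsf{x}_i(p^{-1})\,\dot s_i\,\alpha_i(p)\,\mathsf{x}_i(p^{-1}).
\]
By induction, over $\CC[p_1^{\pm1},\ldots,p_\ell^{\pm1}]$ we obtain
\[
\mathsf{y}_{i_1}(p_1)\cdots\mathsf{y}_{i_k}(p_k)\in u_k\dot w_kh_kU,\qquad
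h_k=s_{i_k}(h_{k-1})\,\alpha_{i_k}(p_k).
\]
Here $u_0=h_0=1$, and $u_{k-1}^{-1}u_k$ lies in the root subgroup of $\beta_k^\vee$. Put $u=u_\ell$.

If the $p_k$ are as in the statement, then the product of the $\mathsf{y}_{i_j}(p_j)$ fixes $L_0$. Also $u_k^{-1}u\in w_kUw_k^{-1}$. Hence $u^{-1}L_0\in S_{w_k}^{w_k\ord h_k}$. The recursion for $h_k$ gives $w_k\ord h_k=\mu_k$.
\end{proof}

\section{Fusion and the zeros of cluster variables}\label{s:fusion}

Let $\KK$ be an algebraic closure of $\CC(\!(\varepsilon)\!)$, with its valuation $\val$. We call $z\in\KK$ \emph{small} if $\val z>0$.

\begin{prop}\label{p:roots}
Suppose that $\psi_{g''}$ occurs in $\psi_g\psi_{g'}$. Then $g''=g+g'+Bd$ for some $d\in\NN^J$. Moreover, there are a small $s\neq0$ and pairwise disjoint multisets $\Omega_j$, for $j\in J$, with the following properties. Each $\Omega_j$ consists of $d_j$ small elements different from $0$ and $s$, and each $z\in\Omega_j$ satisfies
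\begin{equation}\label{e:bethe}
g_j\val(z)+g_j'\val(z-s)+\sum_{k\in J\setminus\{j\}}b_{jk}\sum_{\rho\in\Omega_k}\val(z-\rho)=0.
\end{equation}
\end{prop}

\begin{proof}
Let $m,m',m''$ and $a,a',a''$ correspond to $g,g',g''$.

\smallskip
\noindent\textbf{Step 1: a family of loops.}
By Theorem~\ref{t:BKK}(c), $Z_{m''}^\circ$ lies in the closure of $Z_m^\circ\times Z_{m'}^\circ\times\CC^*$. Put $\mathcal{O}=\CC[\![\varepsilon]\!]$. Choosing a suitable curve, we obtain an $\mathcal{O}$-point of $\BD$ whose generic point lies in $Z_m^\circ\times Z_{m'}^\circ\times\CC^*$ and whose closed point lies in $Z_{m''}^\circ$. It lies over a nonzero $s\in\varepsilon\mathcal{O}$.

Since $H/U$ is quasi-affine, the Beilinson--Drinfeld Grassmannian of $U$ is locally closed in $\BD$ (see~\cite[Prop.~1.2.6 and \S3.1]{Zhu}). It contains the images of both points of the reduced scheme $\operatorname{Spec}\mathcal{O}$, so our $\mathcal{O}$-point factors through it. A $U$-torsor on an affine scheme is trivial. Our point is therefore represented by $u^{-1}$, for some
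\[
u\in U\bigl(\mathcal{O}[t,t^{-1},(t-s)^{-1}]\bigr).
\]
By Lemma~\ref{l:orders}, the vector $uv_{\gamma_k}$ has order $a_k$ at $t=0$ and order $a_k'$ at $t=s$. Its reduction modulo $\varepsilon$ has order $a_k''$ at $t=0$.

\smallskip
\noindent\textbf{Step 2: general position.}
We may replace $u$ by $cu$, with $c\in U(\CC)$, without changing the point of $\BD$. The functionals $v^*_{\omega_i^\vee}\circ c$ span the dual of the fundamental representation. Hence, for general $c$, the function $A_k(u)$ has the same three orders as the vector $uv_{\gamma_k}$.

The zero sets of the $A_k$ are distinct irreducible hypersurfaces of $U$, being the traces on a big cell of distinct translates of Schubert divisors. The locus $V$ where two of them vanish thus has codimension at least two. The elements $c\in U(\KK)$ for which the curve $t\mapsto cu(t)$ meets $V$ form a set of dimension at most $\dim V+1<\dim U$. Since $U(\CC)$ is Zariski dense in $U(\KK)$, we may also assume that no two of the $A_k(u)$ have a common zero in $\KK\setminus\{0,s\}$.

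\smallskip
\noindent\textbf{Step 3: the small zeros.}
We can now write
\[
A_k(u)=t^{a_k}(t-s)^{a_k'}P_k(t),
\]
where $P_k\in\mathcal{O}[t]$ does not vanish at $0$ or at $s$. The reduction of $P_k$ modulo $\varepsilon$ has order $d_k=a_k''-a_k-a_k'$ at $t=0$. In particular $d_k\ge0$. By Hensel's lemma, the multiset $\Omega_k$ of small roots of $P_k$ has $d_k$ elements, and
\begin{equation}\label{e:valP}
\val P_k(z)=\sum_{\rho\in\Omega_k}\val(z-\rho)
\end{equation}
for every small $z$.

If $k$ is frozen, then $\gamma_k=w_\circ\omega_{i_k}^\vee$. By~\eqref{e:ord}, $a_k$ is then a linear function of the weight of $Z_m$. Weights add under multiplication, so $d_k=0$. Thus $d\in\NN^J$, and Lemma~\ref{l:linear}(b) gives $g''=g+g'+Bd$.

\smallskip
\noindent\textbf{Step 4: the exchange relations.}
Let $z\in\Omega_j$. At the point $u(z)\in U(\KK)$, the function $A_j$ vanishes and the other $A_k$ do not. By Theorem~\ref{t:cluster} for $U$, the exchange binomial at $j$ is divisible by $A_j$ in $\CC[U]$. Hence
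\[
\prod_{k\ne j}A_k(u(z))^{b_{kj}^\vee}=-1.
\]
Take valuations and use~\eqref{e:valP}. By Lemma~\ref{l:linear}(a), we have $\sum_kb^\vee_{kj}a_k=-g_j$ and $\sum_kb^\vee_{kj}a'_k=-g'_j$. Also $b_{kj}^\vee=-b_{jk}$ for $k\in J$. This gives~\eqref{e:bethe}.
\end{proof}

\begin{prop}\label{p:MVseparated}
The multiplication of the MV basis $(\psi_g)_{g\in\K}$ is separated.
\end{prop}

\begin{proof}
Keep the notation of Proposition~\ref{p:roots}, with $d\neq0$. We call the elements of $\Omega_k$ \emph{roots of type $k$}, and write $k(\rho)$ for the type of $\rho$. For a root $z$, put
\[
p=\val(z),\qquad q=\val(z-s),\qquad D=\{\rho\in\KK:\val(z-\rho)>\max(p,q)\}.
\]
Thus $D$ is the largest open disc about $z$ containing neither $0$ nor $s$. These discs partition the roots. The positive numbers $p$ and $q$ depend only on $D$, as does $\val(z-\rho)$ for $\rho\notin D$. Let $n\in\NN^J$ count the roots of each type in $D$. The vectors $n$ belonging to the various discs have sum $d$.

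Multiply~\eqref{e:bethe} by $\delta_j$ and sum over all roots in $D$. Since $\delta_jb_{jk}=-\delta_kb_{kj}$, the terms coming from two roots in $D$ cancel. We obtain
\begin{equation}\label{e:balance}
\pair{n}{g}\,p+\pair{n}{g'}\,q+\sum_{\rho\notin D}\pair{n}{B\e_{k(\rho)}}\val(z-\rho)=0,
\end{equation}
where the sum is over the roots outside $D$. For such roots, $0<\val(z-\rho)\le\max(p,q)$. The sum therefore has absolute value at most $C_d\max(p,q)$. It follows that $\pair{n}{g}$ and $\pair{n}{g'}$ cannot both be greater than $C_d$, or both less than $-C_d$. This proves (S1).

Suppose that (S2) fails. Then $|\pair{n}{g'}|>|\pair{n}{g}|+C_d$ for every disc, so~\eqref{e:balance} forces $p>q$ for every disc. Choose a disc $D$ with $p$ minimal. For a root $\rho\notin D$ we then have
\[
p=\min(\val z,\val\rho)\le\val(z-\rho)\le\max(p,q)=p.
\]
The sum in~\eqref{e:balance} is thus $\pair{n}{B(d-n)}\,p=\pair{n}{Bd}\,p$, and
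\[
\pair{n}{g+Bd}\,p+\pair{n}{g'}\,q=0.
\]
Since $\pair{n}{g'}\ne0$, we get $\pair{n}{g+Bd}\pair{n}{g'}<0$. This contradicts the failure of (S2).
\end{proof}

\begin{prop}\label{p:leading}
The element $\psi_{g+g'}$ occurs in $\psi_g\psi_{g'}$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:param} with $p_k=t^{m_k}(t-s)^{m_k'}$. As $s$ varies in $\CC$, the element $u(p)^{-1}$ defines a section of $\BD$. This section lies in $Z_m^\circ\times Z_{m'}^\circ$ for $s\neq0$, and in $Z_{m+m'}^\circ$ for $s=0$. So some component $Z_{m''}$ of $Z_m*Z_{m'}$ meets $Z_{m+m'}^\circ$.

The orders in Lemma~\ref{l:orders} can only increase under specialization, so $a''\le a+a'$. By Proposition~\ref{p:roots} and Lemma~\ref{l:linear}(b), $a''\ge a+a'$. Hence $m''=m+m'$.
\end{proof}

\section{Proof of the main result}\label{s:main}

We now return to an arbitrary $w$, and extend its reduced word to one for $w_\circ$. Extending vectors by zero, we regard the monoid $\K$ for $w$ as a submonoid of the one for $w_\circ$. The columns of $B$ for $w$ then become columns of the matrix for $w_\circ$.

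\begin{prop}\label{p:pointed}
The $\psi_g$ with $g\in\K$ form a basis of $R_w$, and their multiplication is separated. There are scalars $\lambda_g\ne0$ such that $f_g=\psi_g/\lambda_g$ is pointed at $g$. Moreover $f_{\e_k}=x_k$ and $f_{\e_k-\e_{k^-}}=E_k$.
\end{prop}

\begin{proof}
Suppose first that $w=w_\circ$. Let $g\in\K$ and $r\in\NN^\ell$. By Lemma~\ref{l:flag} and Propositions~\ref{p:roots} and~\ref{p:leading}, the product $x^r\psi_g$ is a combination of the $\psi_h$ with $h\preceq r+g$, in which $\psi_{r+g}$ occurs. Taking $g=0$ gives a corresponding statement for $x^r$.

Write $\psi_g=\sum_h\xi_hx^h$ as a Laurent polynomial. Choose $r$ so that $r+h\in\NN^\ell$ whenever $\xi_h\neq0$, and expand both sides of
\[
x^r\psi_g=\sum_h\xi_hx^{r+h}
\]
in the MV basis. If $h$ is maximal among the exponents of $\psi_g$, then $\psi_{r+h}$ occurs on the right, so $h\preceq g$. Hence all of the exponents satisfy $h\preceq g$. Since $\psi_{r+g}$ occurs on the left, $\lambda_g=\xi_g$ is nonzero. Thus $f_g$ is pointed at $g$, and $f_{\e_k}=x_k$.

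The function $E_k$ is pointed at $g=\e_k-\e_{k^-}$, so it is a combination of the $f_h$ with $h\in\K$ and $h\preceq g$. The Lusztig datum of $g$ is $\e_k$. By Lemma~\ref{l:linear}(c), adding $Bd$ with $d>0$ decreases two different entries of the Lusztig datum, so $g+Bd\notin\K$. Hence $E_k=f_g$.

Now let $w$ be arbitrary. Let $d\ge0$ be supported on the mutable indices for $w_\circ$, and suppose that $d_j\neq0$ for some $j$ with $j^+>\ell$. By Lemma~\ref{l:linear}(c), both $Bd$ and the corresponding vector $m$ have a negative entry in some position $q>\ell$.

Such a $d$ therefore cannot occur in the product of two elements $\psi_g$ with $g\in\K$. So these elements span a subalgebra, whose multiplication is separated by Proposition~\ref{p:MVseparated}. This subalgebra contains $E_1,\ldots,E_\ell$, and hence $R_w$. In each weight $\nu$, both algebras have dimension equal to the number of $m\in\NN^\ell$ with $\sum m_k\beta_k=\nu$, so they are equal. Finally, $f_g\in R_w$ is a Laurent polynomial in $x_1,\ldots,x_\ell$, so no such $d$ occurs in its expansion. Thus $f_g$ is pointed for the seed of $R_w$.
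\end{proof}

\begin{prop}\label{p:equal}
We have $f_g=\theta_g$ for all $g\in\K$.
\end{prop}

\begin{proof}
Hypotheses (a) and (b) of Theorem~\ref{t:unique} hold by Proposition~\ref{p:pointed}. For (c), let $j$ be the greatest index with $d_j\neq0$, and put $g=\e_{j^+}-\e_j\in\K$. Then $\pair{d}{g}=-\delta_jd_j<0$. The function $f_g=E_{j^+}$ is a cluster variable, so it equals $\theta_g$ by Theorem~\ref{t:GHKK}(b).
\end{proof}

\begin{lemma}\label{l:scalar}
We have $\lambda_g=1$ for all $g\in\K$.
\end{lemma}

\begin{proof}
Let $f\in\CC[N]$ be nonzero and homogeneous. Only the constants are killed by every $\partial_i$. Hence, if we apply the operators $\partial_i^{\max}$ to $f$ repeatedly in a fixed cyclic order, we eventually reach a nonzero constant $\chi(f)$. By the Leibniz rule, $\chi$ is multiplicative. We have $\chi(\psi_g)=1$ by Theorem~\ref{t:BKK}(b), and $\chi(x_k)=1$ by the normalization of the extremal vectors. Divided powers preserve the Kostant lattices in the representations $L(\omega_i)$, so $\chi(f)\in\ZZ$ for $f\in\ZZ[x_1,\ldots,x_\ell]$.

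For $r\in\NN^\ell$ we have $\psi_r=\lambda_r\theta_r=\lambda_rx^r$. Applying $\chi$ gives $\lambda_r=1$.

For general $g$, choose $r\in\NN^\ell$ with $x^r\theta_g\in\ZZ[x_1,\ldots,x_\ell]$. Then $\lambda_g$ is the coefficient of $x^{r+g}=\psi_{r+g}$ in $\psi_r\psi_g$, so it is a positive integer. But $\lambda_g^{-1}=\chi(\theta_g)=\chi(x^r\theta_g)$ is also an integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Propositions~\ref{p:pointed} and~\ref{p:equal} and Lemma~\ref{l:scalar}, the elements $\psi_g=\theta_g$ with $g\in\K$ form a basis of $R_w$. By linear independence, no other MV basis element and no other theta function lies in $R_w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Parts (a), (c) and (d) follow from Theorems~\ref{t:main}, \ref{t:GHKK} and~\ref{t:BKK}. For (b), let $\psi_Z=\sum_h\xi_hz^h$ be the expansion in an arbitrary extended cluster $z$. Choose $r\ge0$ with $r+h\ge0$ for all of its exponents $h$. By (a), $z^r=\psi_{Z'}$ and $z^{r+h}=\psi_{Z(h)}$ for some stable MV cycles $Z'$ and $Z(h)$, and the $Z(h)$ are distinct. Then $\xi_h$ is the multiplicity of $Z(h)$ in $Z*Z'$.
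\end{proof}

\section{An example}\label{s:example}

Take $G=\mathrm{SL}_3$ and the word $(1,2,1)$. In terms of the matrix entries $n_{ij}$,
\[
x_1=n_{12},\qquad x_2=n_{12}n_{23}-n_{13},\qquad x_3=n_{13},\qquad y_1=x_2/x_3.
\]
The Lusztig data $(1,0,0)$ and $(0,0,1)$ give $g=(1,0,0)$ and $g'=(-1,0,1)$. The corresponding basis elements are $n_{12}$ and $n_{23}=x^{g'}(1+y_1)$, and their product is $x_3+x_2$.

The term $x_2$ has $d_1=1$. It is detected by the family
\[
u=\begin{pmatrix}1&(2t-s)/t&1/(t-s)\\0&1&1/(t-s)\\0&0&1\end{pmatrix},
\]
for which $A_1=(2t-s)/t$, $A_2=1/t$ and $A_3=1/(t-s)$. The three vectors of orders are
\[
a=(-1,-1,0),\qquad a'=(0,0,-1),\qquad a''=(0,-1,-1).
\]
There is one small root, $z=s/2$, and at this root $A_2/A_3=-1$. Equation~\eqref{e:bethe} reads $\val(z)=\val(z-s)$. On the theta side, the same term comes from a single bend on $\e_1^\perp$.

\begin{remark}
Condition (S2) is what distinguishes the MV basis from its relatives. Suppose that there are two mutable vertices with $b_{12}=2=-b_{21}$. Let $d=(1,1)$, and let $g$ have mutable part $(-1,1)$. Then $\theta_g^2=\theta_{2g}+2\theta_{2g+Bd}$, and $2g+Bd$ has mutable part zero. Replacing $\theta_{2g}$ by $\theta_{2g}+c\,\theta_{2g+Bd}$ gives another pointed family containing the cluster monomials. The values $c=1$ and $c=2$ are those taken by the dual canonical and dual semicanonical bases (see~\cite{K22}). Multiplying by $\theta_{g'}$, with $g'$ far from the hyperplanes $n^\perp$ for $0<n\le d$, shows that (S2) forces $c=0$.
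\end{remark}

\section{The Grassmannian and its twist}\label{s:twist}

We first need a symmetry of the MV basis, valid for any $G$. Let $f\mapsto f^*$ be the involution of $\CC[N]$ induced by the anti-automorphism of $N$ which fixes the simple root subgroups pointwise.

\begin{lemma}\label{l:star}
The involution $*$ permutes the MV basis.
\end{lemma}

\begin{proof}
Let $\iota$ be a Chevalley involution of $H$, so that $\iota(S_v^\mu)=S_{vw_\circ}^{-\mu}$. If $Z$ is a stable MV cycle of weight $\nu$, then so is $Z^*=t^{-\nu}\iota(Z)$. Stable MV cycles are invariant under the $\CC[\![t]\!]$-points of the torus. Applying $\iota$ to $\BD$, and then translating by $t^{-\nu}(t-s)^{-\nu'}$, therefore shows that $Z\mapsto Z^*$ respects fusion. So $\psi_Z\mapsto\psi_{Z^*}$ is an algebra automorphism.

Fix a reduced word for $w_\circ$. The elements $w_\ell w_\circ,w_{\ell-1}w_\circ,\ldots,w_\circ$ are the partial products of a second reduced word. The Lusztig datum of $Z^*$ for the second word is the reverse of that of $Z$ for the first. By Proposition~\ref{p:pointed} and Lemma~\ref{l:scalar}, our automorphism sends $E_k$ to $\Delta_{-w_k\omega_{i_k},\,-w_{k-1}\omega_{i_k}}$. This minor is $E_k^*$, by~\cite[Prop.~2.7]{FZ}. Since the $E_k$ generate $\CC[N]$, the automorphism is $*$.
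\end{proof}

Now let $G=\mathrm{SL}_n$, and let $w$ be the Grassmann permutation $i\mapsto i+k\bmod n$. The degree $r$ part of $\CC[\Gr_{k,n}]$ is $L(r\omega_k)$, and $\Psi_{r\omega_k}$ is evaluation on the first $k$ rows of a matrix in $N$. Composing with $*$ gives an isomorphism
\begin{equation}\label{e:cell}
\CC[\Gr_{k,n}]\big/\bigl([1,\ldots,k]-1\bigr)\cong R_w.
\end{equation}
It identifies Scott's cluster structure with that of Theorem~\ref{t:cluster} (see~\cite[\S10]{GLS08}). The initial cluster of $R_w$ corresponds to the Pl\"ucker coordinates
\[
[\{1,\ldots,i\}\cup\{i+j+1,\ldots,j+k\}],\qquad 0\le i<k,\quad 1\le j\le n-k,
\]
which label the Postnikov diagram $\mathcal{R}_{k,n}$ of~\cite[\S8]{MS}. We choose the overall sign of the exchange matrices to agree with~\eqref{e:B}.

\begin{proof}[Proof of Theorem~\ref{t:grass}]
The variables $y_j$ of the Grassmannian have degree zero, so its theta functions are homogeneous. By Theorem~\ref{t:GHKK}(a), they specialize under~\eqref{e:cell} to the theta functions of $R_w$.

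By Theorem~\ref{t:BKK}(a), Lemma~\ref{l:star} and Theorem~\ref{t:main}, an MV basis vector $f\in L(r\omega_k)$ also specializes to a theta function of $R_w$. That theta function lifts to a theta function of the Grassmannian of degree $r$, on choosing the exponent of $[1,\ldots,k]$ suitably. Having the same degree and specialization, this lift equals $f$. By linear independence, the MV basis is exactly the set of theta functions lying in $\CC[\Gr_{k,n}]$. The assertions about cluster monomials and Laurent coefficients now follow as in Corollary~\ref{c:main}.

Every $g$ can be moved into $\K$ by changing its frozen entries, so all theta functions of the Grassmannian are Laurent polynomials. By Theorem~\ref{t:GHKK}(d), the set of theta functions is independent of the seed. The cyclic shift takes seeds to seeds, and so preserves the MV basis. For $k=2$, the twist is the cyclic shift~\cite[\S9]{MS}, so we may assume that $k>2$.

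Let $(x,B)$ be the seed of $\mathcal{R}_{k,n}$. The twist sends each coefficient to a monomial in the coefficients~\cite[\S3]{MS}. By~\cite[\S\S8, 11]{MS}, there is a seed $(\bar x,\bar B)$, with the same principal part as $B$, such that $\twist{x_j}$ is $\bar x_j$ times a monomial in the coefficients for each mutable $j$. Hence $\twist{y_j}=q_j\bar y_j$, where $q_j$ is a Laurent monomial in the coefficients.

We claim that $q_j=1$. Let $x_j'$ be the mutation of $x_j$. Then $\twist{x_j'}$ is $(1+q_j\bar y_j)/\bar x_j$ times a Laurent monomial not involving $\bar x_j$. It lies in $\CC[\Gr_{k,n}]$, so it is a Laurent polynomial in the mutation of $\bar x$ at $j$. This forces $1+\bar y_j$ to divide $1+q_j\bar y_j$, so $q_j\bar y_j$ is a power of $\bar y_j$. Since $k>2$, the vertex $j$ has a mutable neighbour. Comparing the exponents of that neighbour proves the claim.

It follows that the twist sends $\theta_g=x^gF_g(y)$ to $\bar x^{\bar g}F_g(\bar y)$, where $\bar g$ has the same mutable entries as $g$. By Theorem~\ref{t:GHKK}(a), this is a theta function. If $\theta_g$ lies in $\CC[\Gr_{k,n}]$ then so does its twist, which therefore belongs to the MV basis.
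\end{proof}

\begin{remark}
Let $P$ be a Postnikov diagram and $I$ a $k$-subset. Comparing Theorem~\ref{t:grass} with~\cite[Thm.~1.1]{MS} gives a geometric meaning to the dimer configurations of the graph $G_P(I)$ defined there. Fuse the MV cycle of $\twist{[I]}$ with the cycle of a sufficiently divisible monomial in the cluster of $P$. The components of the result correspond to the weights of the dimer configurations, and the multiplicity of each component is the number of configurations of that weight.
\end{remark}

\section{Future directions}\label{s:future}

Theorem~\ref{t:unique} uses very little about $N$, and the key step in Section~\ref{s:fusion} uses only the exchange relations of the dual group. This suggests two questions.

\smallskip
$\bullet$ Goncharov and Shen~\cite{GS} index the components of convolution varieties, and of their analogues on surfaces, by tropical points. Does the argument given here identify the resulting bases with theta bases? This would require a fusion formula in place of Theorem~\ref{t:BKK}(c).

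\smallskip
$\bullet$ Our formula for the Laurent coefficients of a general cluster variable is geometric, and does not give a list of combinatorial objects of the simplicity of dimer configurations. Can such a list be extracted from the positions of the small roots in Proposition~\ref{p:roots}?

\begin{thebibliography}{99}

\bibitem{AK} J. Anderson and M. Kogan, The algebra of Mirkovi\'c--Vilonen cycles in type A, \emph{Pure Appl. Math. Q.} 2 (2006).

\bibitem{BCGMMW} E. Banaian, E. Catania, C. Gaetz, M. Moore, G. Musiker and K. Wright, Twists, higher dimer covers, and web duality for Grassmannian cluster algebras, arXiv:2507.15211.

\bibitem{BGL} P. Baumann, S. Gaussent and P. Littelmann, Bases of tensor products and geometric Satake correspondence, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{BKK} P. Baumann, J. Kamnitzer and A. Knutson, The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures, with an appendix by A. Dranowski, J. Kamnitzer and C. Morton-Ferguson, \emph{Acta Math.} 227 (2021).

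\bibitem{BFZ96} A. Berenstein, S. Fomin and A. Zelevinsky, Parametrizations of canonical bases and totally positive matrices, \emph{Adv. Math.} 122 (1996).

\bibitem{BFZ05} A. Berenstein, S. Fomin and A. Zelevinsky, Cluster algebras III: upper bounds and double Bruhat cells, \emph{Duke Math. J.} 126 (2005).

\bibitem{BZ97} A. Berenstein and A. Zelevinsky, Total positivity in Schubert varieties, \emph{Comment. Math. Helv.} 72 (1997).

\bibitem{EMW} M. Elkin, G. Musiker and K. Wright, Twists of $\Gr(3,n)$ cluster variables as double and triple dimer partition functions, arXiv:2305.15531.

\bibitem{FZ} S. Fomin and A. Zelevinsky, Double Bruhat cells and total positivity, \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{FLL} C. Fraser, T. Lam and I. Le, From dimers to webs, \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{GLS08} C. Geiss, B. Leclerc and J. Schr\"oer, Partial flag varieties and preprojective algebras, \emph{Ann. Inst. Fourier} 58 (2008).

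\bibitem{GLS11} C. Geiss, B. Leclerc and J. Schr\"oer, Kac--Moody groups and cluster algebras, \emph{Adv. Math.} 228 (2011).

\bibitem{GS} A. Goncharov and L. Shen, Geometry of canonical bases and mirror symmetry, \emph{Invent. Math.} 202 (2015).

\bibitem{GY} K. R. Goodearl and M. T. Yakimov, Integral quantum cluster structures, \emph{Duke Math. J.} 170 (2021).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, Canonical bases for cluster algebras, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{K10} J. Kamnitzer, Mirkovi\'c--Vilonen cycles and polytopes, \emph{Ann. of Math.} 171 (2010).

\bibitem{K22} J. Kamnitzer, Perfect bases in representation theory: three mountains and their springs, \emph{Proceedings of the International Congress of Mathematicians 2022}.

\bibitem{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, Monoidal categorification of cluster algebras, \emph{J. Amer. Math. Soc.} 31 (2018).

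\bibitem{KY} S. Keel and T. Y. Yu, The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, \emph{Ann. of Math.} 198 (2023).

\bibitem{MS} R. J. Marsh and J. S. Scott, Twists of Pl\"ucker coordinates as dimer partition functions, \emph{Comm. Math. Phys.} 341 (2016).

\bibitem{MV} I. Mirkovi\'c and K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, \emph{Ann. of Math.} 166 (2007).

\bibitem{Qin} F. Qin, Bases for upper cluster algebras and tropical points, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{Scott} J. S. Scott, Grassmannians and cluster algebras, \emph{Proc. London Math. Soc.} 92 (2006).

\bibitem{Zhu} X. Zhu, An introduction to affine Grassmannians and the geometric Satake equivalence, in \emph{Geometry of moduli spaces and representation theory}, IAS/Park City Math. Ser. 24, Amer. Math. Soc., 2017.

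\end{thebibliography}

\end{document}
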